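\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\mes}{\mathrm{mes}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[Localization for non-analytic multi-frequency operators]{Anderson localization on $\mathbb{Z}^d$ for non-analytic quasi-periodic potentials with frequencies on a submanifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove localization at large coupling, for every phase and most frequencies, for $k$-frequency operators on $\Z^d$ with arbitrary $k,d$. The Fourier coefficients of the potential need only decay like $e^{-(\log|l|)^p}$ with $p$ large. The frequency matrix may be confined to a non-degenerate analytic family of any dimension, even a curve. For Gevrey potentials, the excluded frequencies have measure polynomially small in the coupling.
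\end{abstract}

\maketitle

\section{Introduction and main results}

Localization for quasi-periodic operators on $\Z^d$ was first proved by Chulaevsky and Dinaburg \cite{cd}, for cosine-like functions of one phase. The passage to $k>1$ phases came from combining the multi-scale analysis of Fr\"ohlich and Spencer \cite{fs} with the semi-algebraic and subharmonic techniques of Bourgain and Goldstein \cite{bg}. In this way Bourgain, Goldstein and Schlag \cite{bgs} treated $k=d=2$, and Bourgain \cite{gafa} treated all $k=d$. Jitomirskaya, Liu and Shi \cite{jls} then reached arbitrary $k,d$ and exponentially decaying hopping. Stretched exponential hopping was considered in \cite{shi,liu}. These localization theorems hold for a fixed phase and most frequencies. For $k=1$, Cao, Shi and Zhang \cite{csz} recently proved localization for every Diophantine frequency and almost every phase.

The theorem of \cite{jls} has two restrictions. The first is that the potential must be analytic. For $d=1$, Eliasson \cite{el} and Klein \cite{k1,k2} replaced analyticity by Gevrey regularity and a transversality condition. The second is that each lattice direction must carry its own free frequency, so there are at least $d$ parameters. This is essential to the argument of \cite{jls}. A model with $d=2$ and one parameter was handled by Bourgain and Kachkovskiy \cite{bk}. Here we remove both restrictions for all $k$ and $d$.

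Let $S$ be a self-adjoint Toeplitz matrix on $\ell^2(\Z^d)$ with
\begin{equation}\label{S}
|S(n,n')|\le e^{-\rho|n-n'|^\gamma},\qquad \rho>0,\quad 0<\gamma\le1,
\end{equation}
where $|\cdot|$ is the maximum norm. Let $f:\T^k\to\R$ satisfy, for some $p>1$,
\begin{equation}\label{f}
|\hat f(l)|\le C_f\,e^{-(\log|l|)^p},\qquad l\ne0.
\end{equation}
For every $p$, this class is strictly larger than the union of the Gevrey classes
\begin{equation}\label{gev}
|\hat f(l)|\le C_f\,e^{-|l|^\beta},\qquad \beta>0.
\end{equation}
Let $A$ be a real analytic map from a connected neighborhood of $[0,1]^b$ to the real $d\times k$ matrices, where $b\ge1$ is arbitrary. We study
\begin{equation}\label{op}
H=S+\lambda f(x+nA(\omega))\delta_{nn'},\qquad x\in\T^k,\quad \omega\in[0,1]^b.
\end{equation}

A \emph{blow-up} of $A$ is a non-constant map $\pi:\R^b\to\R^k$ that is a locally uniform limit of maps
$$s\mapsto \xi_\nu\big(A(\omega_\nu+t_\nu s)-A(\omega_\nu)\big),$$
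where $\xi_\nu\in\R^d$, $t_\nu\downarrow0$, and $\omega_\nu$ tends to a point of $[0,1]^b$. We call $(f,A)$ \emph{non-degenerate} if
\begin{itemize}
\item[(N1)] $\xi A$ is non-constant for every $\xi\in\R^d\setminus\{0\}$;
\item[(N2)] for every blow-up $\pi$ and every $y\in\T^k$, the function $f(y+\pi(s))$ has a non-zero derivative of positive order at $s=0$.
\end{itemize}
By (N1) and compactness, there are $r\ge1$ and $c>0$ such that, near $[0,1]^b$,
\begin{equation}\label{r}
\max_{1\le|\alpha|\le r}|\xi\,\partial^\alpha A(\omega)|\ge c|\xi|.
\end{equation}
Blow-ups are polynomials of degree at most $r$ (see Section \ref{patches}). When $r=1$, they are the linear maps $s\mapsto \xi\,(dA(\omega)s)$ with $\xi\neq0$.

\smallskip
{\bf Example 0.} Let $k=b=b_1+\dots+b_d$ and $nA(\omega)=(n_1\omega^1,\dots,n_d\omega^d)$ with $\omega^j\in\R^{b_j}$. This is the setting of \cite{jls}. For analytic $f$, (N2) is the non-degeneracy condition of that paper.

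{\bf Example 1.} Let $A$ run over all matrices, so $b=dk$. Then (N2) says that $f$ is not flat at any point, which is the condition of \cite{k2}.

{\bf Example 2.} Let $b=1$, $k=d$, and let the potential be $f(x_1+n_1\omega,\dots,x_d+n_d\omega)$. Then (N2) says that $f$ is nowhere flat along any line. Since every phase is allowed, we may take $x_1=\dots=x_d$. This is the situation that \cite{jls} singles out as beyond its method.

{\bf Example 3.} Let $f$ be analytic and non-constant on every line, for instance $f=\sum_j2^j\cos2\pi x_j$. Then \emph{every} family satisfying (N1) is non-degenerate. Indeed, if (N2) failed, $f$ would be constant on a non-constant polynomial curve. Arcs of such a curve near infinity accumulate, modulo $\Z^k$, on a line, and $f$ would be constant on that line.

\smallskip
We say that $H$ has \emph{Anderson localization} if its spectrum is pure point and each eigenfunction satisfies $|\psi(n)|\le C_\psi e^{-\frac\rho2|n|^\gamma}$. It has \emph{dynamical localization} if $\sup_t\sum_n|n|^s|e^{-itH}(n,n_0)|^2<\infty$ for all $s>0$ and all $n_0$.

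\begin{thm}\label{main}
There is $p_0=p_0(b,d,k,r,\gamma)$ with the following property. Suppose \eqref{f} holds with $p\ge p_0$, and $(f,A)$ is non-degenerate. Then there are $\kappa,\lambda_0>0$, depending on $f,A,\rho,\gamma$, and for every $\lambda_*\ge\lambda_0$ a set $\Omega\subset[0,1]^b$, such that:
\begin{enumerate}
\item $\mes([0,1]^b\setminus\Omega)\le(\log\lambda_*)^{-\kappa}$. If $f$ satisfies \eqref{gev}, in particular if $f$ is analytic, then $\mes([0,1]^b\setminus\Omega)\le\lambda_*^{-\kappa}$.
\item For every $\lambda\ge\lambda_*$ and every $x\in\T^k$, the operator \eqref{op} has Anderson and dynamical localization for all $\omega\in\Omega$ outside a set of Hausdorff dimension at most $b-1$.
\end{enumerate}
\end{thm}

{\bf Remarks}
\begin{enumerate}
\item By Example 0, Theorem \ref{main} contains the localization theorems of \cite{bgs,gafa,jls,shi}. It also says more in their setting. The set $\Omega$ is independent of the phase and of $\lambda\geq\lambda_*$, and only a set of codimension one depends on them. The measure bound is polynomial, whereas the induction in \cite{jls} starts at scale $\log\log\lambda$. Unlike \cite{bk}, we do not include an interaction term.
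\item In general $\Omega$ cannot have full measure. For $k=1$, $d=2$ and the cosine potential, there is at every coupling a positive measure set of frequencies with some continuous spectrum \cite{b02}.
\item Our $p_0$ is large. We do not reach all $p>1$, finitely smooth potentials, or power-law hopping. The proof uses Cartan's estimate with an unbounded number of resonant sites, and this is what limits the regularity.
\end{enumerate}

We keep the overall plan of \cite{gafa,jls}: remove frequencies so that every site is surrounded by an annulus without resonances, and then apply Cartan's estimate to the core of the annulus. As in \cite{k1,k2}, the potential is replaced at each scale by a trigonometric polynomial.

The new part is the removal of frequencies. The elimination lemmas of \cite{gafa} need $n\omega$ to move in an open set of phases, which fails on a curve. We show instead that a semi-algebraic set of values of (frequency, phase, energy, coupling) has a holomorphic section over the frequency variable through each of its points, except near a hypersurface of frequencies. Along such a section the phase of a distant site moves fast and everything else moves slowly. We prove the large deviation estimate along all analytic motions of this kind. A tiny move along the section therefore destroys the resonance of the distant site, and so crosses a boundary of smaller dimension. After $k+3$ such moves the dimension is less than $b$, and this confines the frequency to a neighborhood of a hypersurface. The same lemma eliminates double resonances.

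We also work with quasimodes rather than restricted Green's functions. This makes the elementary regions of \cite{bgs,gafa,jls} unnecessary.

Section 2 contains the definitions and the lemma that lowers the dimension. Section 3 contains the multi-scale step. In Section 4 we run the induction and prove Theorem \ref{main}. The holomorphic sections are constructed in the appendix.

\section{Preparations}

\subsection{Notation}
Let $Q_N=\{n\in\Z^d:|n|\le N\}$, let $\chi_\Lambda$ be the projection onto $\ell^2(\Lambda)$, and let $\D(\omega,w)\subset\C^b$ be the open polydisc with center $\omega$ and radius $w$. Constants $C,c$, and the meaning of ``large'', may depend on $f,A,\rho,\gamma$, but not on $\lambda_*$ or on the scale. The exponents in complexity bounds such as $B^C$ depend only on $b,d,k,r$.

Put $E_*=1+\|f\|_\infty+\sum_n|S(0,n)|$. A real point $z=(\omega,y,E,\varepsilon)$ is \emph{admissible} if $|E|\le E_*$ and $0\le\varepsilon\le1/\lambda_*$. Set
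$$h_z=\varepsilon S+\big(f(y+nA(\omega))-E\big)\delta_{nn'},\qquad \tau_nz=(\omega,y+nA(\omega),E,\varepsilon).$$
Thus $h_z=\lambda^{-1}H-E$ when $y=x$ and $\varepsilon=1/\lambda$, and $h_{\tau_nz}$ is a translate of $h_z$.

Let $D(\delta)$ be the least positive integer $D$ with $\sum_{|l|>D}|\hat f(l)|\le\delta/10$, and let $f_D=\sum_{|l|\le D}\hat f(l)e^{2\pi i l\cdot y}$. By \eqref{f},
\begin{equation}\label{D}
D(\delta)\le\exp\big(C(\log\delta^{-1})^{1/p}\big),\qquad\delta\le1/2.
\end{equation}
Moreover, $f_D$ and $\nabla f_D$ are bounded on $|\Im y|\le C/D$, uniformly in $D$.

\subsection{Quasimodes and regular sites}
For finite $\Lambda\subset\Z^d$, define
$$\mu_z(\Lambda)=\min\{\|h_zu\|_{\ell^2(\Z^d)}:\ \mathrm{supp}\,u\subset\Lambda,\ \|u\|_2=1\}.$$
Then $\mu_z(\Lambda)^2$ is the least eigenvalue of $\chi_\Lambda h_z^2\chi_\Lambda$ on $\ell^2(\Lambda)$. The quantity $\mu_z(\Lambda)$ decreases as $\Lambda$ grows, and $\mu_z(n+\Lambda)=\mu_{\tau_nz}(\Lambda)$. Changing the potential on $\Lambda$ by at most $t$ changes $\mu_z(\Lambda)$ by at most $t$. Similarly,
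\begin{equation}\label{lip}
|\mu_z(\Lambda)-\mu_{z'}(\Lambda)|\le CL|z-z'|\qquad\text{if }\Lambda\subset Q_L,\ L\geq1.
\end{equation}

\begin{defn}
A site $n$ is \emph{$(K,a)$-regular} for $z$ if every polynomially bounded $u$ satisfies
$$|u(n)|\le K\|h_zu\|_\infty+\tfrac12\sup_me^{-a|m-n|^\gamma}|u(m)|.$$
\end{defn}

\subsection{Patches and levels}\label{patches}
Write $\pi_{\xi,\omega,t}(s)=\xi(A(\omega+ts)-A(\omega))$. Let $\|\pi_{\xi,\omega,t}\|$ be the largest norm of its Taylor coefficients at $0$ of orders $1,\dots,r$. By \eqref{r}, $\|\pi_{\xi,\omega,t}\|\ge c|\xi|t^r$ for $t\le1$. Hence, on any fixed polydisc and for small $t$, this map differs from its Taylor polynomial of degree $r$ by $O(t\|\pi_{\xi,\omega,t}\|)$. In particular, blow-ups are polynomials.

\begin{lem}\label{unif}
There are an open cube $\cO\supset[0,1]^b$ and $t_0,m_0,c_1>0$ with the following property. The family
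$$\Pi=\{\pi_{\xi,\omega,t}:\ \xi\in\R^d,\ \omega\in\cO,\ 0<t\le t_0,\ \|\pi_{\xi,\omega,t}\|=1\}$$
is bounded on $\D(0,2)$, and
$$\max_{1\le|\alpha|\le m_0}|\partial_s^\alpha f(y+\pi(s))|\ge c_1\qquad\text{for all }\pi\in\Pi,\ y\in\T^k,\ s\in[-1,1]^b.$$
\end{lem}

\begin{proof}
Boundedness was just noted. Suppose the lower bound fails for every choice of $\cO,t_0,m_0,c_1$. We get normalized maps with $t_\nu\to0$ and $\omega_\nu$ tending to $[0,1]^b$. A subsequence converges to a non-constant polynomial $\pi$ such that $f(y+\pi(\cdot))$ is flat at some $s_0$, for some $y$. But $\pi(s_0+\cdot)-\pi(s_0)$ is a blow-up, which contradicts (N2).
\end{proof}

We take $\cO$ so small that \eqref{r} holds on it and $A$ is holomorphic near $\overline\cO$. By continuity in $t$,
\begin{equation}\label{tn}
\text{if $\omega\in\cO$ and $|n|$ is large, then $\pi_{n,\omega,t}\in\Pi$ for some $t\le C|n|^{-1/r}$.}
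\end{equation}

\begin{defn}
A \emph{$\vartheta$-patch} is a holomorphic map $\Gamma(s)=(\omega(s),y(s),E(s),\varepsilon(s))$ on $\D(0,2)$ that is admissible for real $s$, has $\omega(0)\in\cO$, and satisfies
$$|\Gamma(s)-\Gamma(0)-(0,\pi(s),0,0)|\le\vartheta\quad\text{on }\D(0,2)$$
for some $\pi\in\Pi$.
\end{defn}

If $\Gamma$ is a $\vartheta$-patch with $\vartheta$ small, then $\tau_n\Gamma$ is a $C(1+|n|)\vartheta$-patch. The small constant $c_0$ in the next definition is fixed in Lemma \ref{init}.

\begin{defn}
Let $N\ge0$, $0<\delta,\eta<1$ and $\cG\subset\cO$. The triple $(N,\delta,\eta)$ is a \emph{level of rate $a$ on $\cG$} if
\begin{itemize}
\item[(L1)] whenever $z$ is admissible, $\omega\in\cG$ and $\mu_z(Q_N)\ge\delta$, the site $0$ is $(\delta^{-2},a)$-regular for $z$;
\item[(L2)] for every $c_0(N+1)^{-2}$-patch $\Gamma$,
$$\mes\{s\in[-1,1]^b:\ \omega(s)\in\cG,\ \mu_{\Gamma(s)}(Q_N)<4\delta\}\le\eta.$$
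\end{itemize}
\end{defn}

A level remains a level if $a$ or $\cG$ is decreased, or if $\eta$ is increased.

\subsection{Semi-algebraic sets}
A set has \emph{complexity at most $B$}, where $B\ge2$, if it is a Boolean combination of sign conditions on at most $B$ real polynomials of degree at most $B$. We use two standard facts, always in a bounded number of variables.
\begin{itemize}
\item If $X$ has complexity at most $B$, then its projections, its closure and its connected components have complexity at most $B^C$. There are at most $B^C$ components. See \cite[Chapters 11, 14, 16]{bpr}.
\item If $X$ is semi-algebraic and non-empty, then $\dim(\overline X\setminus X)<\dim X$. See \cite[Proposition 2.8.13]{bcr}.
\end{itemize}
We put $\dim\emptyset=-\infty$.

\begin{lem}[Holomorphic sections]\label{sec}
Let $Y\subset\R^b\times\R^m$ have complexity at most $B$. There is a non-zero polynomial $\Delta_Y$ on $\C^b$, of degree at most $B^C$, with the following property. Suppose $(\omega_0,\zeta_0)\in Y$ and $\Delta_Y$ has no zero in $\D(\omega_0,w)$. Then there is a holomorphic map $\varphi:\D(\omega_0,B^{-C}w)\to\C^m$ such that
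$$\varphi(\omega_0)=\zeta_0,\qquad|\varphi|\le C|\zeta_0|,\qquad(\omega,\varphi(\omega))\in Y\ \text{ for real }\omega.$$
Here $C=C(b,m)$. In particular, if $\dim Y<b$, then $\Delta_Y$ vanishes on the projection of $Y$ to $\R^b$.
\end{lem}

The proof is in the appendix. Let $\cT(\Delta,w)$ be the set of $\omega\in\cO$ at distance at most $w$ from a complex zero of $\Delta$.

\begin{lem}\label{tube}
If $\Delta\not\equiv0$ has degree at most $B$ and $0<w\le1$, then $\cT(\Delta,w)$ can be covered by $CBw^{1-b}$ cubes of side $8w$.
\end{lem}

\begin{proof}
Let $Z=\{\Delta=0\}$. Take a maximal $4w$-separated subset of $\cT(\Delta,w)$, and a point of $Z$ within $w$ of each of its elements. The polydiscs of radius $w$ about these points are disjoint and lie in $W=\{|\Re\omega|\le C,\ |\Im\omega|\le2w\}$. By Lelong's inequality, each contains a part of $Z$ of $(2b-2)$-dimensional volume at least $cw^{2b-2}$. By Wirtinger's theorem, the volume of $Z\cap W$ is the sum of the volumes of its projections to the $b$ coordinate hyperplanes, counted with multiplicity. (See \cite{ch} for both facts.) This sum is at most $CBw^{b-1}$.
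\end{proof}

Let $\cK=[0,1]^k\times[-E_*,E_*]\times[0,1/\lambda_*]$. The function $f_D(y+mA(\omega))$ is holomorphic and bounded by $e^{CD(1+|m|)}$ on a fixed complex neighborhood of $\overline\cO\times[0,1]^k$. By Chebyshev expansion, there are real polynomials $V_m(\omega,y)$ with
\begin{equation}\label{poly}
\begin{gathered}
|V_m(\omega,y)-f(y+mA(\omega))|\le\delta/5\quad\text{on }\cO\times[0,1]^k,\\
\deg V_m\le C\big((1+|m|)D(\delta)+\log\delta^{-1}\big).
\end{gathered}
\end{equation}
Define $\tilde h_z$ and $\tilde\mu_z$ using the potential $V_m$. Then $|\tilde\mu_z-\mu_z|\le\delta/5$ on $\cO\times\cK$. The inequality $\tilde\mu_z(\Lambda)<t$ is decided by the signs of the coefficients of the characteristic polynomial of $\chi_\Lambda(\tilde h_z^2-t^2)\chi_\Lambda$. These coefficients are real polynomials in $z$.

\begin{lem}[Lowering the dimension]\label{desc}
There is $C_1=C_1(b,d,k,r)\geq1$ such that the following holds for large $B$. Let $(N,\delta,\eta)$ be a level on $\cG$ with $N,\ \log\delta^{-1},\ D(\delta)\le B$. Let $Y\subset\R^b\times\cK$ have complexity at most $B$, and let $B^{C_1}\le L_0<L$.

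Then $\deg\Delta_Y\le B^{C_1}$, and there is $Y'\subset Y$, of complexity at most $L^{C_1}$, with $\dim Y'\le\dim Y-1$ and the following property. Suppose $z=(\omega,\zeta)\in Y$ and
\begin{itemize}
\item[(i)] $\omega\notin\cT(\Delta_Y,L_0^{-1/(2r)})$;
\item[(ii)] all real points within $\eta^{1/b}$ of $\omega$ lie in $\cG$;
\item[(iii)] $\mu_z(n+Q_N)<3\delta$ for some $n$ with $L_0<|n|\le L$.
\end{itemize}
Then there is $z'\in Y'$ with $|z'-z|\le\eta^{1/b}$.
\end{lem}

\begin{proof}
Let $X_n=\{z\in Y:\tilde\mu_z(n+Q_N)<\frac72\delta\}$ and
$$Y'=\bigcup_{L_0<|n|\le L}Y\cap\overline{X_n}\cap\overline{Y\setminus X_n}.$$
By \eqref{poly}, $Y'$ has complexity at most $L^C$. Each point of $Y'$ lies in $\overline X\setminus X$, where $X$ is $X_n$ or $Y\setminus X_n$ for some $n$. Hence $\dim Y'\le\dim Y-1$.

Let $z$ and $n$ satisfy (i)--(iii), so that $z\in X_n$. Take $C_1$ large. By (i) and Lemma \ref{sec}, there is a bounded section $\varphi$ through $z$ on $\D(\omega,L_0^{-2/(3r)})$. Choose $t\le CL_0^{-1/r}$ as in \eqref{tn}, and put
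$$z(s)=(\omega+ts,\varphi(\omega+ts)).$$
Cauchy's estimate gives $|z(s)-z|\le CL_0^{-1/(3r)}|s|$ on $\D(0,2)$. Since $nA(\omega+ts)=nA(\omega)+\pi_{n,\omega,t}(s)$, the map $\tau_nz(s)$ is a $CL_0^{-1/(3r)}$-patch. As $L_0\ge B^{C_1}$, it is a $c_0(N+1)^{-2}$-patch.

The cube $|s|\le\eta^{1/b}$ has measure greater than $\eta$. By (ii) and (L2), it contains a point $s$ with $\mu_{z(s)}(n+Q_N)\ge4\delta$. Then $z(s)\notin X_n$. The path $z(us)$, $0\le u\le1$, lies in $Y$ and joins $X_n$ to $Y\setminus X_n$. It therefore meets $Y'$, and it stays within $\eta^{1/b}$ of $z$.
\end{proof}

\section{Resolvent-type estimates and the multi-scale step}

We drop the subscript $z$ when it is fixed.

\begin{lem}\label{iter}
Suppose all sites of a finite set $U$ are $(K,a)$-regular. Then every polynomially bounded $u$ satisfies
$$|u(n)|\le2K\|hu\|_\infty+\sup_{m\notin U}e^{-a|m-n|^\gamma}|u(m)|,\qquad n\in\Z^d.$$
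In particular, $\mu(U)\ge(2K|U|^{1/2})^{-1}$.
\end{lem}

\begin{proof}
Denote the supremum by $w(n)$, and assume $g=\|hu\|_\infty<\infty$. Since $t^\gamma$ is subadditive, $e^{-a|m-n|^\gamma}w(m)\le w(n)$. Also $|u|\le w$ off $U$. Suppose that $M=\max_U(|u|-2Kg-w)$ is positive and attained at $n$. Then $|u|\le2Kg+w+M$ everywhere. Regularity of $n$ gives
$$|u(n)|\le Kg+\tfrac12(2Kg+w(n)+M),$$
so $M\le M/2$, a contradiction. For the last claim, take $u$ supported in $U$.
\end{proof}

\begin{lem}\label{ann}
Let $L$ be large and $\ell=\sqrt L$. Suppose $L_0\le\ell/2$, $\frac\rho2\le a\le\frac{3\rho}4$, $(\log L)^2\le T\le L^{\gamma/4}$ and $1\le K\le e^{T/2}$. If all sites with $L_0<|n|\le L$ are $(K,a)$-regular and $\mu(Q_\ell)\ge e^{-T}$, then $0$ is $(e^{2T},a-\rho L^{-\gamma/2})$-regular.
\end{lem}

\begin{proof}
Put $g=\|hu\|_\infty$, $M=\max_{Q_\ell}|u|$ and $w=\sup_{|m|>L}e^{-a|m|^\gamma}|u(m)|$. By Lemma \ref{iter}, for all $m$,
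$$|u(m)|\le2Kg+e^{-a\,\mathrm{dist}(m,Q_{L_0})^\gamma}M+e^{a|m|^\gamma}w.$$
Let $\chi=\chi_{Q_\ell}$. Then $h\chi u=\chi hu+\varepsilon[S,\chi]u$. The commutator involves only pairs $(n,m)$ with exactly one point in $Q_\ell$. For such a pair,
$$|m|^\gamma\le\ell^\gamma+|n-m|^\gamma,\qquad\mathrm{dist}(m,Q_{L_0})^\gamma+|n-m|^\gamma\ge(\ell/2)^\gamma.$$
Consequently
$$|S(n,m)u(m)|\le e^{-\frac\rho4|n-m|^\gamma}\big(2Kg+e^{-a(\ell/2)^\gamma}M+e^{a\ell^\gamma}w\big).$$
Summing over the pairs, we obtain
$$M\le\|\chi u\|_2\le e^T\|h\chi u\|_2\le C\ell^de^T\big(Kg+e^{-a(\ell/2)^\gamma}M+e^{a\ell^\gamma}w\big).$$
Since $T\le\ell^{\gamma/2}$, the term containing $M$ can be absorbed. This gives $|u(0)|\le e^{2T}g+\frac12e^{\rho\ell^\gamma}w$. It remains to note that $\ell^\gamma\le L^{-\gamma/2}|m|^\gamma$ for $|m|>L$.
\end{proof}

\begin{lem}[Cartan's estimate]\label{car}
Let $s_1\in\R^b$ and $M\ge1$. Let $g$ be holomorphic on $\D(s_1,10t)$, with $|g|\le e^M$ and $|g(s_1)|\ge e^{-M}$. Then, for $T\ge0$,
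$$\mes\{s\in\R^b:\ |s-s_1|\le t,\ |g(s)|\le e^{-T}\}\le Ct^be^{-cT/M}.$$
\end{lem}

\begin{proof}
For $b=1$ this is the classical estimate \cite[Chapter I, Theorem 11]{lev}. In general, apply it on each real line through $s_1$ and integrate in polar coordinates.
\end{proof}

We now fix the constants. Let $q$ be an integer, and define $J$ and $P$, by
\begin{equation}\label{const}
q\ge\max\{2r(C_1^2+4),\ 4(d+3)/\gamma\},\qquad J=k+3,\qquad P=q^{2J+1}.
\end{equation}
For an integer $R$, put
$$R_i=R^{q^i},\qquad\mathcal A_j=\{n:R_{2j+1}<|n|\le R_{2j+2}\},\qquad w_{R,j}=R_{2j+1}^{-1/(2r)}.$$
We shall construct a decreasing sequence of sets $\cG_R\subset\cO$. Suppose that $\cG_{R-1}$ is given.

\begin{defn}\label{prep}
The integer $R$ is \emph{prepared} if there are levels $(N_j,\delta_j,\eta_j)$, $-1\le j<J$, of rate $\frac{2\rho}3+\frac2R$ on $\cG_{R-1}$ such that, with $\delta_J=1$,
\begin{itemize}
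\item[(P1)] $N_j\le R$, \ $e^{-\sqrt R}\le\delta_{-1}\le\delta_0\le\dots\le\delta_{J-1}$, \ and $D(\delta_0)\le R$;
\item[(P2)] $\eta_j\le(\delta_{j+1}/R)^{4bP}$ for $0\le j<J$, \ and $\eta_{-1}\le\big(\delta_0/(R\,D(e^{-R^P}))\big)^{4bP}$.
\end{itemize}
\end{defn}

Let $R$ be large and prepared. Put $Y_0=\R^b\times\cK$. For $0\le j<J$, let $Y_{j+1}=Y_j'$ be given by Lemma \ref{desc}, applied with the $j$th level and
$$B=R_{2j}^{C_1},\qquad L_0=R_{2j+1},\qquad L=R_{2j+2}.$$
The hypotheses hold by (P1) and \eqref{const}. Since $\dim Y_0=b+k+2$, we have $\dim Y_J<b$. The polynomials $\Delta_{R,j}=\Delta_{Y_j}$, $0\le j\le J$, have degree at most $R_{2j}^{C_1^2}$. By Lemma \ref{tube} and \eqref{const},
\begin{equation}\label{meas}
\mes\bigcup_{j=0}^J\cT(\Delta_{R,j},3w_{R,j})\le R^{-2}.
\end{equation}
Define
\begin{equation}\label{GR}
\cG_R=\big\{\omega:\ \omega+[-R^{-P},R^{-P}]^b\subset\cG_{R-1}\big\}\setminus\bigcup_{j=0}^J\cT(\Delta_{R,j},2w_{R,j}).
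\end{equation}
For $0\le j<J$, we say that $j$ is \emph{free} for $z$ if $\mu_z(n+Q_{N_j})\ge\delta_j$ for all $n\in\mathcal A_j$.

\begin{thm}\label{free}
If $z$ is admissible and $\omega\in\cG_R$, then some $j$ is free for $z$.
\end{thm}

\begin{proof}
By periodicity we may assume $z\in Y_0$. Suppose that for each $j$ there is $n_j\in\mathcal A_j$ with $\mu_z(n_j+Q_{N_j})<\delta_j$. Starting from $z_0=z$, we construct points $z_j=(\omega_j,\zeta_j)\in Y_j$ with $|z_{j+1}-z_j|\le\eta_j^{1/b}$.

Suppose $z_0,\dots,z_j$ have been found. By (P1) and (P2),
$$|z_j-z|\le\sum_{0\le i<j}(\delta_{i+1}/R)^{4P}\le\delta_jR^{-2P}.$$
By \eqref{GR}, we get $\omega_j\notin\cT(\Delta_{R,j},w_{R,j})$. If $j<J$, then all real points within $\eta_j^{1/b}$ of $\omega_j$ lie in $\cG_{R-1}$, again by \eqref{GR}. Also, \eqref{lip} gives $\mu_{z_j}(n_j+Q_{N_j})<3\delta_j$. So Lemma \ref{desc} provides $z_{j+1}$.

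We end with a point $z_J\in Y_J$ such that $\Delta_{R,J}(\omega_J)\ne0$. Since $\dim Y_J<b$, this contradicts Lemma \ref{sec}.
\end{proof}

\begin{thm}\label{step}
Let $R$ be large and prepared, and let $N=R^{P^2}$.
\begin{itemize}
\item[(a)] If $z$ is admissible, $\omega\in\cG_R$ and $\mu_z(Q_{R^P})\ge e^{-R}$, then $0$ is $(e^{2R},\frac{2\rho}3+\frac1R)$-regular.
\item[(b)] For every $c_0(N+1)^{-2}$-patch $\Gamma$,
$$\mes\{s\in[-1,1]^b:\ \omega(s)\in\cG_R,\ \mu_{\Gamma(s)}(Q_N)<4e^{-R^P}\}\le e^{-R}.$$
\end{itemize}
\end{thm}

\begin{proof}
Put $\Lambda_j=Q_{\sqrt{R_{2j+2}}}$ and $T_j=R_{2j+1}^{d+3}$. Then $\Lambda_j\subset Q_{R^P}$, $|\Lambda_j|\le R^P$ and $T_j\le R_{2j+2}^{\gamma/4}\le R^{P/2}$.

If $\omega\in\cG_R$ and $j$ is free for $z$, then all sites of $\mathcal A_j$ are $(\delta_j^{-2},\frac{2\rho}3+\frac2R)$-regular by (L1). Lemma \ref{ann} then shows that, for $R\le T\le T_j$,
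\begin{equation}\label{imp}
\mu_z(\Lambda_j)\ge e^{-T}\ \Longrightarrow\ 0\text{ is }\big(e^{2T},\tfrac{2\rho}3+\tfrac1R\big)\text{-regular}.
\end{equation}
Taking $T=R$ and using Theorem \ref{free}, we obtain (a).

For (b), let $\Sigma_{n,j}$ be the set of $s\in[-1,1]^b$ such that $\omega(s)\in\cG_R$, $j$ is free for $\tau_n\Gamma(s)$, and $\mu_{\Gamma(s)}(n+\Lambda_j)<e^{-T_j}$. Suppose $\omega(s)\in\cG_R$ and $s$ lies in no $\Sigma_{n,j}$ with $n\in Q_N$. By Theorem \ref{free} and \eqref{imp}, all sites of $Q_N$ are $(e^{2R^{P/2}},\frac{2\rho}3)$-regular. Lemma \ref{iter} then gives $\mu_{\Gamma(s)}(Q_N)\ge4e^{-R^P}$. It therefore suffices to prove
\begin{equation}\label{goal}
\mes\,\Sigma_{n,j}\le Ce^{-cR^2}.
\end{equation}

Fix $n$ and $j$, and replace $\Gamma$ by $\tau_n\Gamma$. All the maps $\tau_m\Gamma$, $m\in\Lambda_j$, are $(C/N)$-patches. In particular, their derivatives are bounded on $\D(0,3/2)$, and (L2) for the level with index $-1$ applies to them.

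Let $D=D(e^{-R^P})$. Let $G(s)$ be the matrix $\chi_{\Lambda_j}h_{\Gamma(s)}^2\chi_{\Lambda_j}$ with $f$ replaced by $f_D$. It is holomorphic, and $\|G\|,\|\nabla G\|\le C$ for $|s|<3/2$, $|\Im s|\le1/D$. For real $s$, the square root of its least eigenvalue is within $e^{-R^P}$ of $\mu_{\Gamma(s)}(\Lambda_j)$.

Divide $[-1,1]^b$ into equal cubes of side $t$, where
$$\tfrac12\delta_0^4R^{-2P}D^{-1}\le t\le\delta_0^4R^{-2P}D^{-1}.$$
Consider a cube $I$ that contains a point $s_0\in\Sigma_{n,j}$. We compare a Schur complement of $G$ at points of $\Sigma_{n,j}$ with its value at one good point of $I$.

\emph{The Schur complement.} Let $U=\Lambda_j\setminus Q_{R_{2j+1}}\subset\mathcal A_j$, and let $G_U$ be the corresponding principal submatrix of $G$. Since $j$ is free at $s_0$, Lemma \ref{iter} gives $G_U(s_0)\ge\delta_0^4R^{-P}/16$. By the choice of $t$,
$$\|G_U(s)^{-1}\|\le32\delta_0^{-4}R^P\le e^R\qquad\text{on }\D(s_0,11t).$$
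Let $F(s)$ be the Schur complement of $G_U(s)$ in $G(s)$. It is a holomorphic $M\times M$ matrix on this polydisc, where $M=|Q_{R_{2j+1}}|$, and $\|F\|\le e^{2R}$. The matrix $F$ is invertible exactly when $G$ is. In that case block inversion gives
\begin{equation}\label{schur}
\|F^{-1}\|\le\|G^{-1}\|\le Ce^{2R}(1+\|F^{-1}\|).
\end{equation}

\emph{A good point.} For $s\in I$ we have $|\omega(s)-\omega(s_0)|\le t\le R^{-P}$, so $\omega(s)\in\cG_{R-1}$. By (P2), $|\Lambda_j|\eta_{-1}<t^b$. Hence (L2) provides $s_1\in I$ with
$$\mu_{\Gamma(s_1)}(m+Q_{N_{-1}})\ge\delta_{-1}\qquad\text{for all }m\in\Lambda_j.$$
By (L1), (P1) and Lemma \ref{iter}, $\|G(s_1)^{-1}\|\le e^R$. Thus $|\det F(s_1)|\ge e^{-RM}$, while $|\det F|\le e^{2RM}$ on $\D(s_1,10t)$.

\emph{Points of $\Sigma_{n,j}$.} If $s\in I\cap\Sigma_{n,j}$, then $G(s)$ has an eigenvalue at most $4e^{-2T_j}$. By \eqref{schur}, the Hermitian matrix $F(s)$ has an eigenvalue of modulus at most $e^{-T_j}$. Therefore
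$$|\det F(s)|\le e^{-T_j+2RM}\le e^{-T_j/2}.$$

Since $T_j/(RM)\ge cR^2$, Lemma \ref{car} gives $\mes(I\cap\Sigma_{n,j})\le Ct^be^{-cR^2}$. Summing over $I$ proves \eqref{goal}.
\end{proof}

\section{Large deviation theorem and proof of Theorem \ref{main}}

Set $p_0=(2P)^J+1$, and assume $p\ge p_0$.

\begin{thm}[LDT]\label{ldt}
For large $\lambda_*$ there is $\Omega\subset[0,1]^b$, satisfying part (1) of Theorem \ref{main}, with the following property. For all sufficiently large integers $R$, the triple
$$\big(R^{P^2},\,e^{-R^P},\,e^{-R}\big)$$
is a level of rate $2\rho/3$ on a set that contains all real points within $e^{-R/b}$ of $\Omega$.
\end{thm}

The induction starts from single sites.

\begin{lem}\label{init}
If $c_0$ is small, $\lambda_*$ is large and $\lambda_*^{-1/2}\le\delta\le c$, then $(0,\delta,C\delta^{1/m_0})$ is a level of rate $3\rho/4$ on $\cO$.
\end{lem}

\begin{proof}
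The numbers $\mu_z(Q_0)$ and $|f(y)-E|$ differ by at most $C\varepsilon\le\delta/2$. If $\mu_z(Q_0)\ge\delta$, then
$$|u(0)|\le\frac2\delta\Big(\|hu\|_\infty+\varepsilon\sum_m|S(0,m)||u(m)|\Big).$$
This gives (L1), by \eqref{S} and $\varepsilon/\delta\le\lambda_*^{-1/2}$.

For a $c_0$-patch, put $g(s)=f(y(s))-E(s)$. By Cauchy's estimate and Lemma \ref{unif}, if $c_0$ is small, then $g$ is bounded in $C^{m_0+1}$ and $\max_{1\le|\alpha|\le m_0}|\partial^\alpha g|\ge c_1/2$ on $[-1,1]^b$. Cover this cube by a bounded number of cubes, on each of which one directional derivative of $g$, of some order $m\in[1,m_0]$, is at least $c$ in modulus. On each segment in that direction, the set $\{|g|<5\delta\}$ has length at most $C\delta^{1/m}$. Fubini's theorem gives (L2).
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{ldt}]
We choose a large integer $R_*$ below, and put $\cG_R=\cO$ for $R\le R_*$. We show by induction that every $R>R_*$ is prepared, defining $\cG_R$ by \eqref{GR}.

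By a \emph{level of order $R'$} we mean a level $(N,e^{-R'^P},e^{-R'})$ with $N\le R'^{P^2}$, of rate $\frac{2\rho}3+R'^{-P}$ on $\cG_{R'^P}$. Apply Theorem \ref{step}(a) at $R'^P$ and Theorem \ref{step}(b) at $R'$. We obtain:
\begin{equation}\label{ord}
\text{if $R'$ and $R'^P$ are prepared, a level of order $R'$ with $N=R'^{P^2}$ exists.}
\end{equation}
If $R'^P\le R/2$, a level of order $R'$ has the rate and the domain required in Definition \ref{prep}.

\smallskip
\emph{Case 1: general $f$.} Let $R_*=\lfloor(\frac12\log\lambda_*)^{1/P}\rfloor$. Lemma \ref{init} provides levels of all large orders $R'\le R_*$. Let $R>R_*$, and suppose all integers in $(R_*,R)$ are prepared. By \eqref{ord}, levels of all large orders $R'$ with $R'^P\le R/2$ are then available. Take the $j$th level to have order $R^{(j)}$, where
$$R^{(-1)}=\lceil R^{1/(4P^2)}\rceil,\qquad R^{(j)}=\lceil(\log R)^{2(2P)^{J-1-j}}\rceil\quad(0\le j<J).$$
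The bounds on $N_j$ and $\delta_j$ in (P1) are immediate. By \eqref{D},
$$\log D(\delta_0)\le C(\log R)^{(2P)^J/p}\le\log R,$$
so (P1) holds. For $0\le j<J-1$, the order $R^{(j)}$ is comparable to $(R^{(j+1)})^{2P}$, and $R^{(J-1)}\ge(\log R)^2$. This gives the first part of (P2). The second part follows from $\log D(e^{-R^P})\le CR^{P/p}$ and $P/p<1/(4P^2)$.

\smallskip
\emph{Case 2: $f$ satisfies \eqref{gev}.} Now $D(\delta)\le(\log\delta^{-1})^\sigma$ for small $\delta$ and some $\sigma\ge1$. In particular, $D(e^{-R^P})\le R^{P\sigma}$. Put
$$\tau=\frac1{4\sigma P^2},\qquad\theta=\frac1{12m_0bP},\qquad R_*=\lfloor\lambda_*^{\kappa_1}\rfloor,\qquad R_{**}=(2R_*)^{\tau^{-J-1}}.$$
Here $\kappa_1>0$ is so small that $R_{**}^{1+P\sigma}\le\lambda_*^{\theta^{J+2}}$.

For $R_*<R\le R_{**}$, use Lemma \ref{init} with $\delta_j=\lambda_*^{-\theta^{j+2}}$, $-1\le j<J$. Then (P1) holds because $R\geq\lambda_*^{\kappa_1}$. Moreover,
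$$\eta_j=C\delta_j^{1/m_0}\le\big(\lambda_*^{-2\theta^{j+3}}\big)^{4bP}\le\big(\delta_{j+1}R^{-1-P\sigma}\big)^{4bP},$$
which gives (P2).

For $R>R_{**}$, take the $j$th level to have order $R^{(j)}=\lceil R^{\tau^{j+2}}\rceil$, $-1\le j<J$. These orders exceed $R_*$, so the levels exist by \eqref{ord} and the inductive hypothesis. We have $N_j\le CR^{1/4}$, $\log\delta_{-1}^{-1}\le CR^{1/4}$ and $D(\delta_0)\le CR^{1/4}$, so (P1) holds. Each $R^{(j)}$ is at least a fixed positive power of $R$. For $j<J-1$ it is comparable to $(R^{(j+1)})^{1/\tau}$, and $1/\tau>P$. This gives (P2).

\smallskip
In both cases, put
$$\Omega=[0,1]^b\setminus\bigcup_{R>R_*}\bigcup_{j=0}^J\cT(\Delta_{R,j},3w_{R,j}).$$
By \eqref{meas}, $\mes([0,1]^b\setminus\Omega)\le1/R_*$. This is the required bound.

Let $e_R=\sum_{i>R}i^{-P}$. Then $e_{R-1}=e_R+R^{-P}$, and $e_R\le w_{R,j}$ for $0\le j\le J$. Induction on $R\ge R_*$, using \eqref{GR}, shows that $\cG_R$ contains all real points within $e_R$ of $\Omega$. Since $e_{R^P}\ge e^{-R/b}$ for large $R$, the theorem follows from \eqref{ord}.
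\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Fix $x\in[0,1]^k$ and $\lambda\ge\lambda_*$.

\smallskip
\emph{Double resonances.} Let $L$ be a large power of $2$, and let $R=\lceil(\log L)^2\rceil$. Let $(N,\delta,\eta)$ be the level given by Theorem \ref{ldt} for this $R$. Using the polynomials \eqref{poly}, define
$$Y=\big\{z=(\omega,x,E,1/\lambda):\ \omega\in\R^b,\ |E|\le E_*,\ \det(\chi_{Q_{2N}}\tilde h_z\chi_{Q_{2N}})=0\big\}.$$
For each $\omega$ there are finitely many such $E$, so $\dim Y\le b$. By \eqref{D} and $p>2P$, the numbers $N$, $\log\delta^{-1}$, $D(\delta)$ and the complexity of $Y$ are all $L^{o(1)}$. Apply Lemma \ref{desc} with the annulus $U_L=\{L<|n|\le L^2\}$. It gives a set $Y'$ with $\dim Y'<b$. Put
$$\mathcal E_L=\cT(\Delta_Y,L^{-1/(2r)})\cup\cT(\Delta_{Y'},\eta^{1/b}).$$

Here $\deg\Delta_Y\le L^{o(1)}$ and $\deg\Delta_{Y'}\le L^C$. Let $\alpha>0$. By Lemma \ref{tube}, $\mathcal E_L$ is covered by cubes whose sides, raised to the power $b-1+\alpha$, sum to at most
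$$L^{o(1)-\alpha/(2r)}+L^Ce^{-\alpha(\log L)^2/b}.$$
This is summable over the powers of $2$. Hence $\mathcal E=\limsup_L\mathcal E_L$ has Hausdorff dimension at most $b-1$.

Fix $\omega\in\Omega\setminus\mathcal E$. We claim that for all large $L$ and all $|E|\le E_*$, at least one of the following holds at $z=(\omega,x,E,1/\lambda)$:
\begin{itemize}
\item[(I)] all sites of $Q_N$ are $(\delta^{-2},2\rho/3)$-regular;
\item[(II)] all sites of $U_L$ are $(\delta^{-2},2\rho/3)$-regular.
\end{itemize}
Suppose both fail. By (L1), $\mu_z(Q_{2N})<\delta$, and $\mu_z(n+Q_N)<\delta$ for some $n\in U_L$. The first inequality shows that $\chi_{Q_{2N}}\tilde h_z\chi_{Q_{2N}}$ has an eigenvalue of modulus less than $2\delta$. Changing $E$ by less than $2\delta$, we thus get $\tilde z\in Y$ with $\mu_{\tilde z}(n+Q_N)<3\delta$. Since $\omega\in\Omega\setminus\mathcal E_L$, Lemma \ref{desc} gives a point of $Y'$ within $\eta^{1/b}$ of $\tilde z$. By Lemma \ref{sec}, $\Delta_{Y'}$ vanishes at its frequency. So $\omega\in\mathcal E_L$, a contradiction.

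\smallskip
\emph{Anderson localization.} By Shnol's theorem (see \cite{han} for long-range operators), for spectrally almost every $E$ the equation $h_z\psi=0$ has a non-zero polynomially bounded solution. Let $\psi$ be such a solution. If (I) holds, then Lemma \ref{iter} gives
\begin{equation}\label{I}
|\psi(n)|\le\sup_{|m|>N}e^{-\frac{2\rho}3|m-n|^\gamma}|\psi(m)|.
\end{equation}
If this happened for infinitely many $L$, we would have $\psi=0$. So (II) holds for all large $L$, and
\begin{equation}\label{II}
|\psi(n)|\le\sup_{m\notin U_L}e^{-\frac{2\rho}3|m-n|^\gamma}|\psi(m)|.
\end{equation}
Given $n$ with $|n|$ large, choose $L$ with $L^{3/2}\le|n|<(2L)^{3/2}$. For $m\notin U_L$ we have $|m-n|\ge(1-o(1))\max(|m|,|n|)$. Hence \eqref{II} yields $|\psi(n)|\le e^{-\frac\rho2|n|^\gamma}$ for large $|n|$. It follows that the spectrum is pure point and that all eigenfunctions have this decay.

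\smallskip
\emph{Dynamical localization.} Let $\{\psi_i\}$ be an orthonormal eigenbasis, and fix $n_0$. For large $|n|$, choose $L$ as above. Let $\mathcal I$ be the set of $i$ whose eigenvalue satisfies (I) for this $L$. In \eqref{I} and \eqref{II}, bound the square of the supremum by the sum of the squares, and use $\sum_i|\psi_i(m)|^2=1$. This gives
$$\sum_{i\in\mathcal I}|\psi_i(n_0)|^2\le e^{-cN^\gamma},\qquad\sum_{i\notin\mathcal I}|\psi_i(n)|^2\le e^{-c|n|^\gamma}.$$
Since $N^\gamma\ge R^2\ge c(\log|n|)^4$, the Cauchy--Schwarz inequality gives, for large $|n|$,
$$\sup_t|e^{-itH}(n,n_0)|\le\sum_i|\psi_i(n)\psi_i(n_0)|\le e^{-(\log|n|)^2}.$$
All moments are therefore bounded.
\end{proof}

\appendix
\section{Holomorphic sections}

We prove Lemma \ref{sec}. Following roots along iterated discriminants is the idea of Zariski equisingularity. Related constructions are the arc-wise analytic trivializations of Parusi\'nski and P\u{a}unescu \cite{pp} and the complex cells of Binyamini and Novikov \cite{bn}. We need only one section through a given point, with a polynomial bound on its radius, and this has a short proof.

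The complexity of a holomorphic map means the complexity of its graph as a real semi-algebraic set. The first lemma is a form of the classical distortion theorem for multivalent functions \cite{hay}.

\begin{lem}\label{val}
Let $g$ be holomorphic and nowhere zero on $\D(\omega_0,w)$, with complexity at most $B$. Then $|g-g(\omega_0)|\le\frac14|g(\omega_0)|$ on $\D(\omega_0,B^{-C}w)$.
\end{lem}

\begin{proof}
Restrict $g$ to a disc of radius $w/2$ in a coordinate direction, centered at a point of $\D(\omega_0,w/2)$. The level sets of the restriction have at most $B^C$ components. So it is either constant or takes each value at most $B^C$ times. The image of $\log g$ therefore contains no disc of radius $\pi(B^C+1)$, since such a disc contains more than $B^C$ points congruent modulo $2\pi i$. By Bloch's theorem, $|\nabla\log g|\le CB^C/w$ on $\D(\omega_0,w/2)$. The lemma follows by integration.
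\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{sec}]
We prove the following statement by induction on $m$.

\smallskip
\emph{Let $\mathcal P$ be a family of at most $B$ real polynomials in $(\omega,\zeta)\in\C^b\times\C^m$, of degree at most $B$. There is $\Delta\not\equiv0$, of degree at most $B^C$, with the following property. If $(\omega_0,\zeta_0)$ is real and $\Delta$ has no zero in $\D(\omega_0,w)$, then there is a holomorphic map $\varphi$ on $\D(\omega_0,B^{-C}w)$, real at real points and of complexity at most $B^C$, such that $\varphi(\omega_0)=\zeta_0$, $|\varphi|\le C|\zeta_0|$, and each member of $\mathcal P$ vanishes either identically or nowhere on the graph of $\varphi$.}

\smallskip
This implies the lemma. Indeed, the polynomials defining $Y$ then have constant signs on the real part of the graph, which is connected.

For $m=0$, take $\Delta$ to be the product of the non-zero members of $\mathcal P$. For $m\geq1$, call this product $F_0$. After a generic real rotation of $\zeta=(\zeta',u)$, the leading coefficient of $F_0$ in $u\in\C$ is a non-zero polynomial $\kappa_0(\omega)$ in $\omega$ alone. Put $F=uF_0$. Let $\mathcal P'$ consist of the principal subresultant coefficients of $F$ and $\partial_uF$ with respect to $u$. These are polynomials in $(\omega,\zeta')$, and their number and degrees are at most $B^C$. The inductive hypothesis for $\mathcal P'$ gives $\Delta'$ and $\varphi'$. Set $\Delta=\kappa_0\Delta'$.

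\smallskip
\emph{The roots.} On the polydisc where $\varphi'$ is defined, the polynomial $F(\omega,\varphi'(\omega),\cdot)$ has constant degree. The degree of its greatest common divisor with its derivative is the index of the first non-zero principal subresultant coefficient \cite[Chapter 4]{bpr}, so it is constant too. Hence the number of distinct roots is constant. The roots are then holomorphic functions $a_1,\dots,a_\nu$ that are pairwise distinct at every point. One of them is identically $0$.

Each non-zero $\Phi\in\mathcal P$ divides $F$, and its leading coefficient $\kappa_\Phi$ divides $\kappa_0$. By continuity of roots,
\begin{equation}\label{fac}
\Phi(\omega,\varphi'(\omega),u)=\kappa_\Phi(\omega)\prod_i(u-a_i(\omega))^{m_i}
\end{equation}
with constant exponents $m_i\ge0$.

The graphs of the $a_i$ are the connected components of a set of complexity at most $B^C$. So the $a_i$ and their differences have complexity at most $B^C$. Shrink the polydisc by a factor $B^{-C}$, and write $a_i^0=a_i(\omega_0)$. Lemma \ref{val} gives, for all $i,j$,
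\begin{equation}\label{diff}
|(a_i-a_j)(\omega)-(a_i^0-a_j^0)|\le\tfrac14|a_i^0-a_j^0|.
\end{equation}

\smallskip
\emph{The last coordinate.} Let $\zeta_0=(\zeta_0',u_0)$, and number the roots so that $a_1^0$ is nearest to $u_0$. The function $a_1^*(\omega)=\overline{a_1(\bar\omega)}$ is also one of the roots, and $a_1^*(\omega_0)$ is equally near to $u_0$. Define
$$u(\omega)=u_0+\frac{a_1(\omega)+a_1^*(\omega)}2-\frac{a_1(\omega_0)+a_1^*(\omega_0)}2.$$
This function is holomorphic, is real at real points, and has complexity at most $B^C$.

For every $i$, both $|a_1^0-a_i^0|$ and $|a_1^*(\omega_0)-a_i^0|$ are at most $2|u_0-a_i^0|$. So \eqref{diff} yields
$$|(u-a_i)(\omega)-(u_0-a_i^0)|\le\tfrac12|u_0-a_i^0|.$$
Thus $u-a_i$ vanishes identically or nowhere. By \eqref{fac}, the same is true of every member of $\mathcal P$ on the graph of $\varphi=(\varphi',u)$. Taking $a_i\equiv0$ in the last inequality gives $|u|\le\frac32|u_0|$. This completes the induction.
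\end{proof}

\begin{thebibliography}{99}
\bibitem{bpr} S. Basu, R. Pollack and M.-F. Roy, \emph{Algorithms in Real Algebraic Geometry}, 2nd ed., Springer, 2006.
\bibitem{bn} G. Binyamini and D. Novikov, Complex cellular structures, \emph{Ann. of Math.} 190 (2019).
\bibitem{bcr} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.
\bibitem{b02} J. Bourgain, On the spectrum of lattice Schr\"odinger operators with deterministic potential (II), \emph{J. Anal. Math.} 88 (2002).
\bibitem{gafa} J. Bourgain, Anderson localization for quasi-periodic lattice Schr\"odinger operators on $\Z^d$, $d$ arbitrary, \emph{Geom. Funct. Anal.} 17 (2007).
\bibitem{bg} J. Bourgain and M. Goldstein, On nonperturbative localization with quasi-periodic potential, \emph{Ann. of Math.} 152 (2000).
\bibitem{bgs} J. Bourgain, M. Goldstein and W. Schlag, Anderson localization for Schr\"odinger operators on $\Z^2$ with quasi-periodic potential, \emph{Acta Math.} 188 (2002).
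\bibitem{bk} J. Bourgain and I. Kachkovskiy, Anderson localization for two interacting quasiperiodic particles, \emph{Geom. Funct. Anal.} 29 (2019).
\bibitem{csz} H. Cao, Y. Shi and Z. Zhang, Anderson localization and H\"older continuity of the integrated density of states for analytic quasiperiodic Schr\"odinger operators, arXiv:2603.07180.
\bibitem{ch} E. M. Chirka, \emph{Complex Analytic Sets}, Kluwer, 1989.
\bibitem{cd} V. A. Chulaevsky and E. I. Dinaburg, Methods of KAM-theory for long-range quasi-periodic operators on $\Z^\nu$. Pure point spectrum, \emph{Comm. Math. Phys.} 153 (1993).
\bibitem{el} L. H. Eliasson, Discrete one-dimensional quasi-periodic Schr\"odinger operators with pure point spectrum, \emph{Acta Math.} 179 (1997).
\bibitem{fs} J. Fr\"ohlich and T. Spencer, Absence of diffusion in the Anderson tight binding model for large disorder or low energy, \emph{Comm. Math. Phys.} 88 (1983).
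\bibitem{han} R. Han, Shnol's theorem and the spectrum of long range operators, \emph{Proc. Amer. Math. Soc.} 147 (2019).
\bibitem{hay} W. K. Hayman, \emph{Multivalent Functions}, 2nd ed., Cambridge University Press, 1994.
\bibitem{jls} S. Jitomirskaya, W. Liu and Y. Shi, Anderson localization for multi-frequency quasi-periodic operators on $\Z^d$, \emph{Geom. Funct. Anal.} 30 (2020); arXiv:1908.03805.
\bibitem{k1} S. Klein, Anderson localization for the discrete one-dimensional quasi-periodic Schr\"odinger operator with potential defined by a Gevrey-class function, \emph{J. Funct. Anal.} 218 (2005).
\bibitem{k2} S. Klein, Localization for quasiperiodic Schr\"odinger operators with multivariable Gevrey potential functions, \emph{J. Spectr. Theory} 4 (2014).
\bibitem{lev} B. Ya. Levin, \emph{Distribution of Zeros of Entire Functions}, Amer. Math. Soc., 1980.
\bibitem{liu} W. Liu, Quantitative inductive estimates for Green's functions of non-self-adjoint matrices, \emph{Anal. PDE} 15 (2022).
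\bibitem{pp} A. Parusi\'nski and L. P\u{a}unescu, Arc-wise analytic stratification, Whitney fibering conjecture and Zariski equisingularity, \emph{Adv. Math.} 309 (2017).
\bibitem{shi} Y. Shi, Spectral theory of the multi-frequency quasi-periodic operator with a Gevrey type perturbation, \emph{J. Anal. Math.} 148 (2022); arXiv:1909.08772.
\end{thebibliography}

\end{document}
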